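\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}

\newcommand{\M}{\mathcal M}
\newcommand{\co}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\Or}{\mathcal O}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\Hi}{\mathcal H}
\newcommand{\D}{\mathcal D}
\newcommand{\db}{\bar\partial}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\abs}[1]{\lvert#1\rvert}
\DeclareMathOperator{\curv}{curv}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\re}{Re}

\title[Quantization Bundles on Complex Manifolds]{Quantization Bundles on Arbitrary Compact Complex Manifolds}
\author{Claude}
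\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Kodaira's embedding theorem and Berezin-Toeplitz quantization both begin with a positive holomorphic line bundle, and so apply only to projective manifolds. I show that this restriction disappears if the fiber is allowed to be a Hilbert space. For any real $(1,1)$-form $\omega$ on any compact complex manifold, and any real $s\geq1$, there is a holomorphic Hilbert bundle whose curvature is $s\omega+O(s^{2/3})$. The error can be made bounded precisely when $\omega$ is closed. It follows that every compact complex manifold embeds holomorphically in the Grassmannian of a Hilbert space, that every coherent sheaf on it is a quotient of a holomorphic Hilbert bundle, and that every compact K\"ahler manifold has Toeplitz quantization maps on holomorphic sections for all small values of Planck's constant. The construction also realizes every class in $H^2(\Or^*)$ by a holomorphic projective Hilbert bundle.
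\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
A positive holomorphic line bundle does two jobs. The sections of its powers embed a compact complex manifold in a projective space; this is Kodaira's theorem \cite{kod}. They also form the Hilbert spaces on which functions act as Toeplitz operators; this is K\"ahler quantization \cite{bms}.

Both uses come at the same price. The curvature of a line bundle is a closed form with integral periods, so the manifold must be K\"ahler and must have an integral K\"ahler class. A general complex torus of dimension at least two has no such class, and neither does a general K3 surface. Voisin \cite{voi2} found K\"ahler manifolds which do not even have the homotopy type of a projective manifold. Vector bundles of higher rank do not help, because the determinant of a positive bundle is positive.
\medskip

Two ways around this have been explored. The first keeps the line bundle and relaxes holomorphicity. Laeng \cite{lae} and Popovici \cite{pop} approximate multiples of an irrational K\"ahler class by integral classes which are not of type $(1,1)$. This leads to approximately holomorphic sections and embeddings.

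The second keeps holomorphicity and gives up finite rank. Suppose that the K\"ahler form $\omega$ becomes exact on the universal cover. Hawkins \cite{haw} constructed, for every real $s$, a holomorphic bundle of Hilbert C*-modules with curvature exactly $s\omega$, and used these ``quantization bundles'' in place of the powers of a line bundle. He also showed that any bundle with this curvature gives a line bundle with the same curvature on the universal cover \cite[\S3.2]{haw}. Thus the integrality condition on spheres cannot be avoided in this way, and on a simply connected manifold nothing is gained.

However, the curvature does not need to be exactly scalar. For both embedding and quantization it is enough that it equal $s\omega$ up to a smaller, operator-valued error. The real difficulty is to find any interesting \emph{holomorphic} bundles at all, on a manifold which may have no curves, no divisors, no meromorphic functions and no covering spaces. The purpose of this paper is to show that in infinite rank such bundles always exist, with essentially any prescribed curvature.

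\subsection{Notation}
Throughout, $\M$ is a compact, connected complex manifold of complex dimension $n\geq1$, with a fixed Hermitian metric. As in \cite{haw}, the curvature of a connection $\nabla$ is $i\nabla^2$. So, the metric $e^{-\varphi}$ on a trivial line bundle has curvature $i\partial\db\varphi$.

For $z\in\co^n$, $\abs z:=\max_a\abs{z_a}$. The Sobolev space of Hilbert space valued functions with $k$ square integrable derivatives is $W^k$. Inner products are antilinear in the first argument. Tensor products of Hilbert spaces are completed, and operators on graded tensor products obey the usual sign rule. A \emph{cycle} is an element annihilated by the relevant differential.

\subsection{Hilbert Bundles Defined}
\begin{definition}
A \emph{holomorphic Hilbert bundle} is a bundle with fiber $\ell^2$ whose transition functions are holomorphic maps to $\GL(\ell^2)$, in the operator norm topology. It is \emph{Hermitian} if it has a metric which is given locally by a norm-smooth function with values in the positive invertible operators.
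\end{definition}
Such a bundle $Q$ has a Chern connection, given by the usual formula. Its curvature, $\curv Q$, is a $(1,1)$-form with values in bounded operators. I measure such forms by the supremum over $\M$ of the operator norm.

The use of the norm topology is important. Direct images provide many fields of Hilbert spaces, but these need not be locally trivial; see \cite{l-s}.

The Grassmannian, $\Gr(\Hi)$, is the complex Banach manifold of closed subspaces of a Hilbert space $\Hi$. The chart at $K\subset\Hi$ consists of the graphs of bounded operators $K\to K^\perp$.

\subsection{Prelude}
The main result is Theorem~\ref{main}. For any real $(1,1)$-form $\omega$, there are Hermitian holomorphic Hilbert bundles $Q_s$, for all real $s\geq1$, such that
\[
\norm{\curv Q_s-s\omega}\leq Cs^{2/3}.
\]
The right hand side can be replaced by a constant if and only if $d\omega=0$. No condition is placed on the periods of $\omega$ or on the topology of $\M$. This theorem and its proof have the following consequences.
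\begin{enumerate}
\item Every compact complex manifold embeds holomorphically in $\Gr(\ell^2)$ (Thm.~\ref{embedding}).
\item Every coherent sheaf on $\M$ is a quotient of a holomorphic Hilbert bundle (Thm.~\ref{coherent}). With bundles of finite rank, this is true for surfaces \cite{sch}, but Voisin \cite{voi1} showed that it fails for general tori of dimension at least three.
\item Every class in $H^2(\M,\Or^*)$ comes from a holomorphic $\PGL(\ell^2)$-bundle (Cor.~\ref{gerbes}). This is a holomorphic counterpart of the theorem of Dixmier and Douady \cite{d-d}. In finite rank only torsion classes can occur, and these have been realized on special non-algebraic manifolds such as tori \cite{e-n} and K3 surfaces \cite{h-s}.
\item Every compact K\"ahler manifold has Toeplitz maps, acting on holomorphic sections, with the correct classical limit as $s\to\infty$ through all real values (Thm.~\ref{quantization}).
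\end{enumerate}
As far as I know, the main theorem and the first three consequences are new even for K\"ahler manifolds.

The idea is the following. On a polydisc there is a complex of trivial Hilbert bundles which has a one-dimensional kernel near the center and is exact near the boundary. In effect it has compact support, so it can be placed anywhere on any complex manifold. I attach copies of this complex to each other, using each new copy to kill a cohomology class of positive degree, until none is left in degrees $1$ to $n$. The cohomology in degree $0$ then turns out to be a bundle. The estimates do not deteriorate during this infinite process, because the attaching maps are isometries.

The ingredients have precedents. The local model is a Koszul complex of commuting operators, as in Taylor's spectral theory \cite{tay,e-p}. The gluing uses twisted complexes \cite{t-t} in their Dolbeault form \cite{blo}. The iteration is a Hilbert space version of Quillen's small object argument \cite{qui}.
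\medskip

In Section~\ref{twist}, I choose a cover of $\M$ and describe the cocycles by which everything will be twisted. In Section~\ref{complex}, I construct the complex. In Section~\ref{bundle}, I extract a twisted bundle from it, with uniform bounds. In Section~\ref{curvature}, I prove the main theorem. Sections~\ref{sections} and~\ref{Toeplitz} contain the applications to embedding, coherent sheaves and quantization.

\section{The Twist}
\label{twist}
For each $p\in\M$, fix holomorphic coordinates $\zeta^p$, centered at $p$, whose image is the unit polydisc. These can be obtained from finitely many charts by translation and a fixed rescaling. We can therefore assume that they are uniformly bi-Lipschitz, and that the changes of coordinates have uniformly bounded derivatives of each order.

\subsection{Cells}
Let $t>0$ and $\delta_0>0$ be small constants, and let $0<\delta\leq\delta_0$. For each $a=1,\dots,n$, choose a maximal $t^{a+1}\delta$-separated subset of $\M$.
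\begin{definition}
A \emph{cell} $j$ is a pair $(p_j,a)$, where $p_j$ belongs to the $a$'th subset. Its coordinates are $z^j:=\zeta^{p_j}/(t^a\delta)$, and
\begin{align*}
B_j&:=\{\abs{z^j}<\tfrac12\}, & K_j&:=\{\abs{z^j}\leq2\},\\
U_j&:=\{\abs{z^j}<3\}, & U_j^+&:=\{\abs{z^j}<4\}.
\end{align*}
\end{definition}
\begin{lem}\label{chain}
The constants $t$ and $\delta_0$ can be chosen so that for all $\delta\leq\delta_0$:
\begin{enumerate}
\item The number of sets $U_k^+$ which meet a given $U_j^+$ has a bound independent of $j$ and $\delta$.
\item For every $p\in\M$ there are cells $j_1,\dots,j_n$ such that
\[
U_{j_1}\supset B_{j_1}\supset U_{j_2}\supset B_{j_2}\supset\dots\supset U_{j_n}\supset B_{j_n},
\]
and $B_{j_n}$ contains the ball of radius $t^{n+1}\delta$ about $p$.
\end{enumerate}
\end{lem}
\begin{proof}
The first claim is a volume count. For the second, let $j_a$ be a cell of the $a$'th size whose center is within $t^{a+1}\delta$ of $p$. For a constant $C$ independent of $t$, the set $B_{j_a}$ contains the ball of radius $t^a\delta/C$ about its center. The set $U_{j_{a+1}}$ (for $a<n$) and the given ball about $p$ both lie within $Ct^{a+1}\delta$ of that center. Take $t<C^{-2}$.
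\end{proof}
Fix such a chain for each $p$, and write $j(p):=j_1$.

\subsection{The Cocycle}
\begin{definition}
A \emph{twist} is a family of nowhere vanishing holomorphic functions $\gamma_{jkl}$ on $U_j^+\cap U_k^+\cap U_l^+$, equal to $1$ when two indices coincide, such that
\begin{equation}\label{cocycle}
\gamma_{ijl}\gamma_{jkl}=\gamma_{ijk}\gamma_{ikl}.
\end{equation}
\end{definition}
Fix a number $m\geq1$ and a twist with $m^{-1}\leq\abs{\gamma_{jkl}}\leq m$.

Uniformity is essential in what follows, so I adopt a convention. Until the end of Section~\ref{bundle}, a \emph{bound} may depend on $\M$, the coordinates $\zeta^p$, $t$ and $m$. It does not depend on $\delta$, the twist, or the point or cell in question. Forms and derivatives near $p$ are measured in the coordinates $\zeta^p/\delta$. It is equivalent to use the coordinates of any nearby cell. For example, Cauchy's estimates show that the derivatives of $\gamma_{jkl}$ of any given order are bounded on $U_j\cap U_k\cap U_l$.

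\section{The Complex}
\label{complex}
\subsection{The Local Model}
Let $e_\alpha$ be the standard basis of $\ell^2(\N^n)$, where $0\in\N$. Let $S_1,\dots,S_n$ be the backward shifts; these are commuting contractions. Grade
\[
C^*:=\ell^2(\N^n)\otimes\wedge^*\co^n
\]
by exterior degree, and let $e^1,\dots,e^n$ be the basis of $\co^n$. Define
\[
b(z):=\sum_a(S_a-z_a)\otimes e^a\wedge\;,\qquad
\kappa(z):=\sum_\alpha z^\alpha e_\alpha\in C^0\quad(\abs z<1).
\]
Let $\varepsilon:C^*\to\co$ be the coefficient of $e_0\otimes1$; it vanishes in positive degree.
\begin{lem}\label{model}
We have $b^2=0$, $\varepsilon b=0$, $b\kappa=0$ and $\varepsilon(\kappa)=1$. On the region $\abs{z_a}>1$, there is a holomorphic operator $h(z)$ of degree $-1$ such that $bh+hb=1$.
\end{lem}
\begin{proof}
The first two identities hold because the $S_a$ commute and $b$ raises degree. The third holds because $S_a\kappa=z_a\kappa$, and the fourth is clear. For $h$, take $(S_a-z_a)^{-1}$ tensored with the contraction dual to $e^a$.
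\end{proof}

\subsection{Cochains}
Suppose that for each cell $l$ we have a graded Hilbert space $H_l$, concentrated in degrees $0,\dots,n-1$. Let $E_l:=C^*\otimes H_l$. Note that $E_l$ has no elements of negative degree. Fix $r:=5n+2$.
\begin{definition}
A \emph{cochain} over an open set $\Omega\subset U_j$ is a family $x=(x_l)$, where $x_l$ is an $E_l$-valued $(0,*)$-form on $\Omega$, of class $W^r$, which vanishes outside $K_l$. Its degree is the sum of the form degree and the degree in $E_l$.
\end{definition}
The cochains over $U_j$ form a Hilbert space, with the norm $(\sum_l\norm{x_l}^2_{W^r})^{1/2}$ computed in the coordinates $z^j$. Over $U_i\cap U_j$, define
\[
(g_{ij}x)_l:=\gamma_{ijl}\,x_l .
\]
By eq.~\eqref{cocycle}, $g_{ij}g_{jk}=\gamma_{ijk}\,g_{ik}$.

Suppose also that for each $k$ we have a bounded linear map $J_k$, of degree $1$, from $H_k$ to the cochains over $U_k$. Let $J_k\varepsilon$ be the operator-valued form on $U_k$ which sends $c\otimes\eta\in E_k$ to $\varepsilon(c)J_k(\eta)$. For a cochain $x$ over a subset of $U_j$, define
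\begin{equation}\label{D}
D^jx:=\db x+bx+T^jx,\qquad T^jx:=\sum_k g_{jk}(J_k\varepsilon\,x_k),
\end{equation}
where $(bx)_l:=b(z^l)x_l$. Each term is extended by zero, which is possible because of the support condition. Equation \eqref{cocycle} gives
\begin{equation}\label{covariance}
D^ig_{ij}=g_{ij}D^j .
\end{equation}

Let $Z_j$ be the space spanned by the cochains over $U_j$ of degrees $1,\dots,n$ which satisfy $D^jx=0$. By Sobolev's theorem, $D^j$ is continuous from $W^r$ to the continuous forms, so $Z_j$ is a Hilbert space.
\begin{definition}
The system $(H_j,J_j)$ is \emph{admissible} if each $H_j$ is an orthogonal sum $\co u_j\oplus H_j'$, where $u_j$ is a unit vector of degree $0$, $J_ju_j=0$, and $J_j$ maps $H_j'$ isometrically into $Z_j$. It is \emph{saturated} if, in addition, $J_j(H_j')=Z_j$ for all $j$.
\end{definition}
\begin{lem}\label{saturated}
There exists a saturated system.
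\end{lem}
\begin{proof}
Say that $(\tilde H,\tilde J)$ extends $(H,J)$ if $H_j\subset\tilde H_j$ isometrically, with the same $u_j$, and $\tilde J_j$ restricts to $J_j$. In that case $\tilde D^j$ restricts to $D^j$, and so $Z_j\subset\tilde Z_j$ isometrically. I define an increasing family of admissible systems, indexed by the ordinals up to the first uncountable ordinal, $\omega_1$.

Begin with $H_j'=0$. Given an admissible system, define its successor by $\tilde H_j':=Z_j$, with degrees lowered by one. Identify $H_j'$ with its image under $J_j$, and let $\tilde J_j$ on $\tilde H_j'$ be the inclusion of the old cochains among the new ones. This extends the given system. It is admissible because $Z_j\subset\tilde Z_j$.

At a limit ordinal, complete the union. The maps $J_j$ extend by continuity. They remain isometric on $H_j'$, and they take their values in $Z_j$ because that space is closed.

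Now consider the system at $\omega_1$. Any countable subset of $H_l$ lies in a single earlier stage, since a countable set of countable ordinals is bounded below $\omega_1$. The same is true of $E_l$, because $C^*$ is separable. A cochain is continuous, so it has separable range. Thus any $x\in Z_j$ is already a cycle at some stage $\alpha<\omega_1$, and it is in the image of $J_j$ at stage $\alpha+1$.
\end{proof}
Fix a saturated system. These Hilbert spaces need not be separable, but that will be corrected at the end. We will only use two facts about the system: $\norm{J_j}\leq1$, and the following.
\begin{lem}\label{kill}
There is a bounded linear map which assigns to each $x\in Z_j$ a cochain $y$ over $B_j$ such that $D^jy=x$ on $B_j$.
\end{lem}
\begin{proof}
Write $x=J_j\eta$ with $\eta\in H_j'$, so that $\norm\eta=\norm x$. Let $y_j:=\kappa(z^j)\otimes\eta$, and let the other components vanish. By Lem.~\ref{model}, $\db y=by=0$ and $T^jy=J_j\eta$.
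\end{proof}

\subsection{Local Structure}
Near a given point, only a few cells matter. For $\rho_1>0$ and $p\in\M$, let
\[
w:=\zeta^p/\delta,\qquad V:=\{\abs w<\rho_1\}.
\]
Choose $\rho_1$, independently of $p$ and $\delta$, so small that $V\subset B_{j_n}$ and that $V$ has diameter less than $\frac12$ in the coordinates of any cell $l$ for which $K_l$ meets $V$. For such a cell, $V\subset U_l$. Call $l$ \emph{inner} if $V\subset K_l$, and \emph{outer} otherwise. If $l$ is outer, then for some $a$ we have $\abs{z^l_a}>\frac32$ throughout $V$.

Let $E_V$ be the direct sum of the $E_l$ for the inner and outer cells. Formula \eqref{D}, with $j=j(p)$, defines an operator
\[
D=\db+A,\qquad A=b+T,
\]
on all $E_V$-valued $(0,*)$-forms on $V$, with no condition on supports. Whatever $x$ may be, $(Tx)_l$ vanishes outside $K_l$.
\begin{lem}\label{local}
~
\begin{enumerate}
\item $D^2=0$.
\item As a function with values in bounded operators, $A$ is bounded in $\mathcal C^{4n+1}$.
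\item For $0\leq k\leq r$, $A$ and $T$ are bounded on the forms of class $W^k$ with compact support in $V$.
\end{enumerate}
\end{lem}
\begin{proof}
Since $\norm{J_l}\leq1$, the map $v\mapsto Av$ is bounded from $E_V$ to $W^r(V)$, and likewise for $T$. In real dimension $2n$, $W^r$ embeds in the H\"older space $\mathcal C^{r-n-1,1/2}$. This proves the second claim.

The operator $D^2$ is linear over forms, so for the first claim it is enough to apply it to a constant section $c\otimes\eta\in E_k$. We have
\[
D(c\otimes\eta)=bc\otimes\eta+\varepsilon(c)\,g_{jk}J_k\eta .
\]
The first term is a cycle because $b$ is holomorphic and $b^2=\varepsilon b=0$. The second is a cycle by admissibility and eq.~\eqref{covariance}.

For the third claim, we must bound $(\partial^\alpha A)\partial^\beta f$ in $L^2$ when $\abs\alpha+\abs\beta\leq k$. If $\abs\alpha\leq r-n-1$, then $\partial^\alpha A$ is bounded. Otherwise $\abs\alpha\geq n+1$, and so $\partial^\beta f\in W^{n+1}$. Expand $\partial^\beta f$ in a Fourier series on a cube containing $V$. Its coefficients $f_\nu\in E_V$ satisfy $\sum\norm{f_\nu}\leq C\norm f_{W^k}$ by the Cauchy-Schwarz inequality. Each term contributes at most $\norm{(\partial^\alpha A)f_\nu}_{L^2}\leq C\norm{f_\nu}$. The same argument applies to $T$.
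\end{proof}
The first claim holds near every point. With eq.~\eqref{covariance}, it shows that $(D^j)^2=0$ on cochains.

\section{The Bundle}
\label{bundle}
Let $A_0^j$ be the part of $b+T^j$ which has form degree $0$.
\begin{definition}
For $p\in U_j$,
\[
\E^j_p:=\Bigl\{v\in\bigoplus_{l\,:\,p\in K_l}E_l^0\Bigm| A^j_0(p)v=0\Bigr\}.
\]
\end{definition}
This is a closed subspace of the fixed Hilbert space $E^0:=\bigoplus_lE_l^0$, and $g_{ij}(p)$ maps $\E_p^j$ onto $\E_p^i$. It is not zero, because $\E_p^j$ contains $\kappa(z^j(p))\otimes u_j$ when $p\in B_j$. A cochain of degree $0$ is just an $E^0$-valued function. If it is a $D^j$-cycle, then its value at each point $q$ lies in $\E_q^j$.

\subsection{Extension}
The main step is to show that every element of $\E^j_p$ arises in this way.
\begin{lem}\label{extension}
Let $j=j(p)$. There is a bounded linear map which assigns to each $v\in\E_p^j$ a cochain $\Phi_pv$ over $V$, of degree $0$, such that $D^j\Phi_pv=0$ and $(\Phi_pv)(p)=v$.
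\end{lem}
\begin{proof}
Adjoin odd variables $\theta_1,\dots,\theta_n$ of degree $-1$, and let
\[
\iota:=\sum_aw_a\frac\partial{\partial\theta_a},\qquad \D:=D+\iota .
\]
Then $\D^2=0$. Let $\ev X$ be the value at $p$ of the part of $X$ which contains no $\theta_a$ and no $d\bar w_a$. We have $\ev\D Y=A_0(p)\ev Y$. Because $E_V$ vanishes in negative degree, this gives
\begin{equation}\label{ev}
\ev\D Y=0\quad\text{if $Y$ has degree $-1$.}
\end{equation}
I first construct a $\D$-cycle $X$ of degree $0$ with $\ev X=v$, and then remove the variables $\theta_a$. Each step is linear in $v$ and bounded.
\smallskip

\emph{Step 1: A solution to finite order.}
Give each of $w_a$, $\bar w_a$, $d\bar w_a$ and $\theta_a$ weight $1$. The operator $\D_0:=\db+\iota+A_0(p)$ preserves weight, and the other terms in the Taylor expansion of $\D$ raise it. Let
\[
R:=\sum_a\Bigl(\theta_a\frac\partial{\partial w_a}+\bar w_a\frac\partial{\partial(d\bar w_a)}\Bigr).
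\]
On polynomial forms of weight $k$, $\D_0R+R\D_0=k$.

Begin with the constant $X=v$. Then $\D X$ has no term of weight $0$. Suppose that the lowest term $Y$ in the Taylor expansion of $\D X$ has weight $k$, where $1\leq k\leq4n$. Since $\D^2=0$, we have $\D_0Y=0$, and so $Y=\D_0RY/k$. Replacing $X$ by $X-RY/k$ removes this term. By Lem.~\ref{local}, $A$ is smooth enough to do this for all $k\leq4n$.

We obtain a polynomial form $X$ of degree $0$ with $\ev X=v$. A monomial in the $\theta_a$ and $d\bar w_a$ has weight at most $2n$. So, the coefficients of $\D X$ are $O(\abs w^{2n+1})$, and their first derivatives are $O(\abs w^{2n})$.
\smallskip

\emph{Step 2: An exact solution.}
Away from $p$, define the scalar forms
\[
\sigma:=\frac{\sum_a\bar w_a\theta_a}{\sum_a\abs{w_a}^2},\qquad
\tau:=\sigma\sum_{k=0}^{n-1}(-\db\sigma)^k .
\]
Since $\iota\sigma=1$, we have $(\db+\iota)\tau=1$. Thus multiplication by $\tau$ satisfies $\D\tau+\tau\D=1$. The coefficients of $\tau$ are $O(\abs w^{1-2n})$ and their first derivatives are $O(\abs w^{-2n})$.

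Let $\chi$ be a fixed smooth function which equals $1$ near $w=0$ and is supported in $\abs w<\rho_1/2$. Replace $X$ by
\[
\chi X-\tau\D(\chi X).
\]
This is a cycle away from $p$. By Step~1, the second term extends to a $\mathcal C^1$ form which vanishes at $p$. So, we now have a compactly supported $\mathcal C^1$ cycle with $\ev X=v$.
\smallskip

\emph{Step 3: Regularity.}
Cut off the fundamental solution of the flat Laplacian $\db\db^*+\db^*\db$ to the region $\abs w<\rho_1/4r$. Let $P$ be convolution with this kernel, followed by $\db^*$. Then $\db P+P\db=1-S$, where $S$ is convolution with a smooth, compactly supported kernel. The operator $P$ preserves $\mathcal C^1$ and maps $W^k$ to $W^{k+1}$. For a $\mathcal C^1$ cycle $X$,
\[
X-\D PX=SX-P(A+\iota)X-(A+\iota)PX .
\]
This is again a $\mathcal C^1$ cycle, and it has the same value of $\ev$ by eq.~\eqref{ev}. If $X\in W^k$ with $k<r$, then it is in $W^{k+1}$ by Lem.~\ref{local}. After at most $r$ repetitions, we have a cycle $X\in W^r$ with compact support in $V$.
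\smallskip

\emph{Step 4: Supports.}
The components of $X$ may not yet vanish outside the sets $K_l$. Let $h$ act on each outer summand of $E_V$ by the homotopy of Lem.~\ref{model}, and on each inner summand by $0$. Let $\pi$ be the projection onto the inner summands. Since $h$ is holomorphic,
\[
\D h+h\D=1-\pi+Th+hT .
\]
Replace $X$ by the cycle
\[
X-\D hX=\pi X-ThX-hTX .
\]
Each term on the right is in $W^r$, and its $l$'th component vanishes outside $K_l$. The value of $\ev$ is again unchanged. Extend $X$ by zero. It is now a $\D$-cycle over the whole of $U_{j_1}$, and the coefficient of each monomial in the $\theta_a$ is a cochain.
\smallskip

\emph{Step 5: Descent.}
Write $X=\sum_I\theta_IX_I$, so that $X_I$ is a cochain of degree $\abs I$. Suppose that $X$ is a $\D$-cycle over $U_{j_a}$ in which only terms with $\abs I\leq d:=n+1-a$ occur. This is true for $a=1$.

The coefficients $X_I$ with $\abs I=d$ are $D$-cycles, and $1\leq d\leq n$. So, $g_{j_aj}X_I\in Z_{j_a}$. By Lem.~\ref{kill} and eq.~\eqref{covariance}, there are cochains $Y_I$ over $B_{j_a}$ with $DY_I=X_I$. Over $B_{j_a}$, replace $X$ by
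\[
X-(-1)^d\,\D\sum_{\abs I=d}\theta_IY_I .
\]
This removes the terms with $\abs I=d$, and changes those with $\abs I=d-1$ by combinations of the cochains $w_cY_I$. It does not change $\ev X$. If $a<n$, then $B_{j_a}\supset U_{j_{a+1}}$ and we can continue. After $n$ steps, we have a $D$-cycle over $B_{j_n}\supset V$ which contains no $\theta_a$. This is $\Phi_pv$.
\end{proof}

\subsection{Transition Functions}
\begin{thm}\label{twisted}
For each $m\geq1$ there are constants $\rho>0$ and $C$ with the following property. For any $\delta\leq\delta_0$ and any twist with $m^{-1}\leq\abs\gamma\leq m$, there are finitely many polydiscs
\[
V_\mu=\{\abs{\zeta^{q_\mu}}<\rho\delta\}\subset U_{j(\mu)}
\]
and holomorphic maps $G_{\mu\nu}:V_\mu\cap V_\nu\to\GL(\ell^2)$ such that:
\begin{enumerate}
\item The concentric polydiscs of half the radius cover $\M$, and each $V_\mu$ meets at most $C$ others.
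\item $\norm{G_{\mu\nu}}\leq C$ and $G_{\mu\mu}=1$.
\item $G_{\mu\nu}G_{\nu\lambda}=\gamma_{j(\mu)j(\nu)j(\lambda)}\,G_{\mu\lambda}$.
\end{enumerate}
\end{thm}
\begin{proof}
Let $j=j(p)$, and write $\Phi_p(q):\E_p^j\to\E_q^j$ for the evaluation of $\Phi_p$ at $q$. By Sobolev's theorem, this is a bounded $\mathcal C^1$ function of $q$, with values in the operators from $\E_p^j$ to $E^0$. So,
\[
\norm{\Phi_p(q)v-v}\leq C\abs{w(q)}\,\norm v .
\]
If $\abs{w(q)}$ is small, then we can exchange the roles of $p$ and $q$ and conjugate by $g_{j\,j(q)}$. This gives a map $\Psi:\E_q^j\to\E_p^j$ with $\norm{\Psi v-v}\leq C\abs{w(q)}\norm v$. Therefore there is a uniform $\rho$ such that, for $\abs{w(q)}<\rho$, $\Phi_p(q)$ is bounded below by $\frac12$ and $\Phi_p(q)\Psi$ is within $\frac12$ of the identity of $\E^j_q$. So, $\Phi_p(q)$ is an isomorphism with bounded inverse.

Choose the $q_\mu$ to be a maximal separated set, with separation a small multiple of $\rho\delta$. This gives the first claim. Write $j(\mu):=j(q_\mu)$ and $\Phi_\mu:=\Phi_{q_\mu}$, and define $G_{\mu\nu}$ by
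\[
\Phi_\mu G_{\mu\nu}=g_{j(\mu)j(\nu)}\Phi_\nu .
\]
The second and third claims are immediate. Since $(\Phi_\mu^*\Phi_\mu)^{-1}\Phi_\mu^*$ is a $\mathcal C^1$ left inverse of $\Phi_\mu$, the function $G_{\mu\nu}$ is $\mathcal C^1$ in norm. Applying $D^{j(\mu)}$ to its definition gives $\Phi_\mu\db G_{\mu\nu}=0$, so it is holomorphic.

It remains to replace the fibers by $\ell^2$. They are nonzero and mutually isomorphic, so we can identify them unitarily with one Hilbert space. The values of the $G_{\mu\nu}$ generate a separable C*-algebra, which contains their inverses. Restrict to a nonzero cyclic subspace for this algebra, and then take the tensor product with $\ell^2$.
\end{proof}

\begin{cor}\label{gerbes}
Every class in $H^2(\M,\Or^*)$ is the obstruction class of a holomorphic principal $\PGL(\ell^2)$-bundle.
\end{cor}
\begin{proof}
Represent the class by an alternating \v Cech cocycle on a finite cover. For $\delta$ small, each $U_j^+$ is relatively compact in a member of this cover, and the cocycle restricts to a twist for some $m$. The images of the $G_{\mu\nu}$ in $\PGL(\ell^2)$ are the required transition functions.
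\end{proof}

\section{Curvature}
\label{curvature}
A family of local weights $e^{-\varphi_j}$ need not be the metric of any line bundle. The failure is measured by a twist, and Thm.~\ref{twisted} provides a bundle with the opposite twist. Since that bundle has bounded transition functions, it makes only a small contribution to the curvature.
\begin{lem}\label{weights}
Let $\varphi_j$ be smooth real functions on $U_j^+$, and let $f_{jk}=-f_{kj}$ be holomorphic functions on $U_j^+\cap U_k^+$. Suppose that the functions
\[
\varphi_j-\varphi_k-2\re f_{jk}
\]
have $\mathcal C^2$ norm at most $m'$ in the coordinates $z^j$. Then there is a Hermitian holomorphic Hilbert bundle $Q$ such that every point lies in some $U_j$ for which, at that point,
\[
\norm{\curv Q-i\partial\db\varphi_j}\leq C\delta^{-2}.
\]
Here the norm uses the fixed metric of $\M$, and $C$ depends on $m'$ but not on $\delta$, $\varphi$ or $f$.
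\end{lem}
\begin{proof}
The functions $\gamma_{jkl}:=\exp(f_{jl}-f_{jk}-f_{kl})$ form a twist, and $\abs{\log\abs\gamma}\leq\frac32m'$. Apply Thm.~\ref{twisted}, and abbreviate $\varphi_\mu:=\varphi_{j(\mu)}$ and $f_{\mu\nu}:=f_{j(\mu)j(\nu)}$. The functions $e^{f_{\mu\nu}}G_{\mu\nu}$ satisfy the ordinary cocycle condition, so they define a holomorphic Hilbert bundle $Q$.

Choose a partition of unity $\chi_\nu$, supported in the polydiscs of $\frac34$ the radius of the $V_\nu$, with bounded derivatives in the rescaled coordinates. If a vector in $Q$ has components $v_\nu$, define its squared norm to be $\sum_\nu\chi_\nu e^{-\varphi_\nu}\norm{v_\nu}^2$. In the trivialization over $V_\mu$, this metric is $e^{-\varphi_\mu}P_\mu$, where
\[
P_\mu=\sum_\nu\chi_\nu\,e^{\varphi_\mu-\varphi_\nu-2\re f_{\mu\nu}}\,G_{\nu\mu}^*G_{\nu\mu}.
\]
On the polydisc of half the radius, $P_\mu^{-1}$ is bounded. By Cauchy's estimates, $P_\mu$ is bounded there in $\mathcal C^2$ in the rescaled coordinates. The curvature is
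\[
i\partial\db\varphi_\mu+i\db(P_\mu^{-1}\partial P_\mu),
\]
and undoing the rescaling multiplies the bound on the second term by $\delta^{-2}$.
\end{proof}

\begin{thm}\label{main}
Let $\omega$ be a smooth real $(1,1)$-form on a compact complex manifold $\M$.
\begin{enumerate}
\item There are a constant $C$ and Hermitian holomorphic Hilbert bundles $Q_s$, for all real $s\geq1$, such that
\[
\norm{\curv Q_s-s\omega}\leq Cs^{2/3}.
\]
\item The bundles can be chosen so that $\norm{\curv Q_s-s\omega}\leq C$ for all $s\geq1$ if and only if $d\omega=0$.
\end{enumerate}
\end{thm}
\begin{proof}
Let $\delta:=\delta_0s^{-1/3}$. In the coordinates $\zeta=\zeta^{p_j}$, write $\omega=i\sum\omega_{ac}\,d\zeta_a\wedge d\bar\zeta_c$ and define
\[
\psi_j:=\sum_{a,c}\omega_{ac}(p_j)\,\zeta_a\bar\zeta_c .
\]
Then $i\partial\db\psi_j=\omega+O(\delta)$ within distance $O(\delta)$ of $p_j$.

Suppose that $U_j^+$ meets $U_k^+$. The function $\psi_j-\psi_k$ has uniformly bounded derivatives in the coordinates $\zeta$, and its complex Hessian at $p_j$ is $O(\delta)$. So, its second order Taylor polynomial at $p_j$ is $2\re f'_{jk}$ plus a Hermitian form with coefficients $O(\delta)$, where $f'_{jk}$ is a holomorphic polynomial. It follows that $\psi_j-\psi_k-2\re f'_{jk}$ is $O(\delta^3)$ in the rescaled $\mathcal C^2$ norm on $U_j^+\cap U_k^+$. Make this choice for one ordering of each pair, and set $f'_{kj}:=-f'_{jk}$.

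Since $s\delta^3$ is constant, Lem.~\ref{weights} applies to $\varphi_j:=s\psi_j$ and $f_{jk}:=sf'_{jk}$, with $m'$ independent of $s$. The resulting bundle has curvature
\[
s\omega+O(s\delta)+O(\delta^{-2})=s\omega+O(s^{2/3}).
\]

Now suppose that $d\omega=0$. Fix a small $\delta$, independent of $s$, and let $\psi_j$ be a real potential for $\omega$ on the whole domain of $\zeta^{p_j}$. If $U_j^+$ meets $U_k^+$, then $\psi_j-\psi_k$ is pluriharmonic on a polydisc containing both sets. It therefore equals $2\re f'_{jk}$ exactly, for a holomorphic function $f'_{jk}$. Lemma~\ref{weights} applies with $m'=0$, and the error is bounded.

Conversely, suppose that $R_s:=\curv Q_s-s\omega$ is bounded independently of $s$. Trivialize $Q_s$ over a coordinate ball by radial parallel transport. The connection form is then a radial integral of the curvature, so it is the sum of a scalar form and a uniformly bounded form $a_s$. The Bianchi identity reads
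\[
s\,d\omega+dR_s+[a_s,R_s]=0 .
\]
Multiply by a test form and integrate by parts. The last two terms stay bounded as $s\to\infty$, so $d\omega=0$.
\end{proof}

\section{Holomorphic Sections}
\label{sections}
In this section, $\omega$ is the positive $(1,1)$-form of the Hermitian metric on $\M$, and $Q_s$ is given by Thm.~\ref{main}. I do not assume that $\M$ is K\"ahler.

I need the Bochner-Kodaira-Nakano identity in Demailly's form \cite[Ch.~VII, \S\S1--2]{dem}. On forms with values in a Hermitian holomorphic bundle $Q$,
\begin{equation}\label{BKN}
\db\db^*+\db^*\db=\square'+[\curv Q,\Lambda]+\Theta .
\end{equation}
Here $\Lambda$ is the adjoint of multiplication by $\omega$, the operator $\square'$ is nonnegative, and $\Theta$ is an operator of order $0$ which depends only on $\omega$. If $\omega$ is K\"ahler, then $\Theta=0$ and $\square'=\partial\partial^*+\partial^*\partial$. This is a local identity whose proof does not involve the rank of $Q$, so it holds for Hilbert bundles. The same is true of Friedrichs' lemma, by which smooth forms are dense in the graph norms.

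\subsection{Solving the Dolbeault Equation}
It will be convenient to allow additional coefficients. A \emph{flat superconnection} is a finite rank, graded, smooth Hermitian bundle $F^*$, with an operator $D_F$ of degree $1$ on $\Omega^{0,*}(\M,F^*)$ which satisfies the Leibniz rule for $\db$ and has square zero. The trivial line bundle with $D_F=\db$ is an example. Write $D$ for the induced differential on forms with values in $F^*\otimes Q_s$.
\begin{lem}\label{Hormander}
Let $F^*$ be a flat superconnection in degrees $\leq0$, and let $C_0>0$. The following holds for all sufficiently large $s$. Suppose that $\psi$ is a decreasing limit of smooth functions whose complex Hessians are $\geq-C_0\omega$. If $\beta$ is a smooth cycle of degree $1$ with $\int\abs\beta^2e^{-\psi}<\infty$, then $\beta=Du$ for some $u$ with $\int\abs u^2e^{-\psi}<\infty$.
\end{lem}
\begin{proof}
First let $\psi$ be smooth, and use the norms with weight $e^{-\psi}$. Regard $Q_s$-valued $(0,q)$-forms as $(n,q)$-forms with values in $Q_s\otimes K_\M^{-1}$. On these, $[\omega,\Lambda]=q$, and $[i\partial\db\psi+C_0\omega,\Lambda]\geq0$. For $q\geq1$ and $s$ large, eq.~\eqref{BKN} therefore gives
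\[
\norm{\db u}^2+\norm{\db^*u}^2\geq\tfrac s2\norm u^2 .
\]

An $F^*\otimes Q_s$-valued form of total degree $1$ has only components of form degree $q\geq1$. In local unitary frames of $F^*$, the operator $D$ differs from $\db$ by a term which is bounded independently of $s$ and $\psi$. Using a fixed partition of unity, we obtain
\[
s\norm u^2\leq C\bigl(\norm{Du}^2+\norm{D^*u}^2+\norm u^2\bigr)
\]
in total degree $1$. For $s\geq2C$, H\"ormander's duality argument \cite{hor} gives a solution of $Du=\beta$ with $\norm u\leq\norm\beta$. For general $\psi$, take a weak limit of the solutions for the approximating weights.
\end{proof}
Let $\psi_p:=\chi(\zeta^p)\log\sum_a\abs{\zeta_a^p}^2$, where $\chi\geq0$ is a fixed cutoff function equal to $1$ near $0$. Adding a small positive constant inside the logarithm shows that $\psi_p$ satisfies the hypothesis of Lem.~\ref{Hormander}, with $C_0$ independent of $p$.

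\subsection{Embedding}
\begin{thm}\label{embedding}
For $s$ sufficiently large, let $\Hi_s$ be the Hilbert space of holomorphic sections of $Q_s$. Then
\[
p\mapsto\{u\in\Hi_s\mid u(p)=0\}
\]
is a holomorphic embedding of $\M$ in $\Gr(\Hi_s)$. In particular, every compact complex manifold embeds holomorphically in $\Gr(\ell^2)$.
\end{thm}
\begin{proof}
Prescribe $1$-jets of holomorphic sections at two points $p\neq q$. Choose a smooth section $u_0$ which is holomorphic near both points and has these jets. Apply Lem.~\ref{Hormander} to $\beta=\db u_0$, with $F^*$ trivial and $\psi=(n+1)(\psi_p+\psi_q)$. The solution $u$ is holomorphic near $p$ and $q$, and the weight forces it to vanish to second order there. So, $u_0-u\in\Hi_s$ has the prescribed jets. In particular, $\Hi_s$ is infinite-dimensional. It is separable because $L^2(\M,Q_s)$ is.

This shows that evaluation at each point is surjective, and that different points give different kernels. Let $K$ be the kernel at $p_0$. In a local trivialization, evaluation at $p$ is a norm-holomorphic function of $p$, by Cauchy's estimates. Write it as $(\alpha(p),\alpha'(p))$ on $K\oplus K^\perp$. Near $p_0$, $\alpha'$ is invertible and the kernel is the graph of $-(\alpha')^{-1}\alpha$. So, the map is holomorphic. Its derivative at $p_0$ is $-(\alpha')^{-1}d\alpha$, which is injective because sections in $K$ can have any derivative at $p_0$. An injective immersion of a compact manifold is an embedding.
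\end{proof}

\subsection{Coherent Sheaves}
I use the following theorem of Block \cite[\S4]{blo}; see also \cite[Ch.~5--6]{bsw}. Any coherent sheaf $\F$ on a compact complex manifold is the only cohomology sheaf, in degree $0$, of some flat superconnection. Moreover, any flat superconnection is locally isomorphic to the Dolbeault complex of a holomorphic complex of trivial bundles.

We can assume that $F^*$ lies in degrees $\leq0$. Indeed, if its top degree is $k>0$, then the component $F^{k-1}\to F^k$ of $D_F$ is surjective. A smooth complement to its kernel generates a contractible submodule, and dividing by this removes $F^k$.
\begin{thm}\label{coherent}
Every coherent sheaf $\F$ on $\M$ is a quotient of the sheaf of holomorphic sections of a Hilbert bundle. This can be taken to be a finite sum of copies of $Q_s^*$, for any sufficiently large $s$.
\end{thm}
\begin{proof}
Let $p\in\M$, and represent a germ $f\in\F_p$ by a smooth local cycle $\tilde f$. Let $v$ be a local holomorphic section of $Q_s$ with $v(p)\neq0$. Let $\chi$ be a cutoff function which equals $1$ near $p$. Then $\beta:=D(\chi\tilde f\otimes v)$ vanishes near $p$. Solve $Du=\beta$ by Lem.~\ref{Hormander}, with $\psi=n\psi_p$.

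Pairing the global cycle $\chi\tilde f\otimes v-u$ with a local holomorphic section $\eta$ of $Q_s^*$ gives a locally square integrable cycle with values in $F^*$. By the Dolbeault lemma, this defines a local section of $\F$. We thus have a homomorphism $\Or(Q_s^*)\to\F$. If $\eta(v)=1$ near $p$, then the image of $\eta$ is $f$ minus the class of $\eta(u)$.

This last class lies in $\mathfrak m_p\F_p$, where $\mathfrak m_p$ is the maximal ideal. To see this, pass to the local holomorphic model on a small ball. The component of $\eta(u)$ of highest form degree is $\db$-closed. If that degree is positive, then we can remove it by subtracting a boundary. H\"ormander's theorem for the plurisubharmonic weight $n\psi_p$ allows us to do so within the same weighted $L^2$ space. Repeating this, we reach a holomorphic section of $F^0$ with finite weighted norm, and such a section vanishes at $p$.

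By Nakayama's lemma, finitely many of these homomorphisms are jointly surjective at $p$. By coherence they are jointly surjective near $p$, and $\M$ is compact.
\end{proof}

\section{The Toeplitz Construction}
\label{Toeplitz}
Now suppose that $\omega$ is K\"ahler, and choose the $Q_s$ so that $\curv Q_s-s\omega$ is bounded. Let $\Pi_s$ be the orthogonal projection from $L^2(\M,Q_s)$ onto $\Hi_s$.
\begin{definition}
The Toeplitz operator of $f\in\mathcal C(\M)$ is $T_s(f):=\Pi_sf:\Hi_s\to\Hi_s$.
\end{definition}
This is a unital, completely positive map. In coordinates for which $\omega=i\sum d\zeta_a\wedge d\bar\zeta_a$ at a given point, let
\[
B(f,g):=\sum_a\frac{\partial f}{\partial\zeta_a}\frac{\partial g}{\partial\bar\zeta_a}.
\]
With the conventions of \cite{haw}, the Poisson bracket is $\{f,g\}=iB(f,g)-iB(g,f)$. The next proof follows the plan of \cite[\S4.3]{haw}, but needs no derivatives of the curvature.
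\begin{lem}\label{product}
For smooth $f$ and $g$, and $s$ sufficiently large,
\[
\norm{T_s(f)T_s(g)-T_s(fg)+s^{-1}T_s(B(f,g))}\leq Cs^{-2}\norm f_{\mathcal C^2}\norm g_{\mathcal C^2}.
\]
\end{lem}
\begin{proof}
By eq.~\eqref{BKN}, the Dolbeault Laplacian on $Q_s$-valued $(0,1)$-forms is $s+N$, where $N$ is the sum of $\partial\partial^*$ (acting on the corresponding $(n,1)$-forms) and a uniformly bounded operator. Thus $N\geq-C_1$. Since $\partial^*$ is a contraction of $\nabla^{0,1}$, we also have
\[
\norm{\abs N^{1/2}\alpha}^2\leq\langle\alpha\vert(N+2C_1)\alpha\rangle\leq C\bigl(\norm{\nabla^{0,1}\alpha}^2+\norm\alpha^2\bigr)
\]
for any smooth $(0,1)$-form $\alpha$.

For $s>C_1$, $1-\Pi_s=\db^*(s+N)^{-1}\db$. Let $u,u'\in\Hi_s$ be unit vectors, and let $\alpha:=\db g\otimes u$ and $\alpha':=\db\bar f\otimes u'$. Then
\begin{align*}
\langle u'\vert(T_s(f)T_s(g)-T_s(fg))u\rangle
&=-\langle\alpha'\vert(s+N)^{-1}\alpha\rangle\\
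&=-s^{-1}\langle\alpha'\vert\alpha\rangle+s^{-1}\langle\alpha'\vert N(s+N)^{-1}\alpha\rangle .
\end{align*}
The first term is $-s^{-1}\langle u'\vert T_s(B(f,g))u\rangle$. The second is at most
\[
s^{-1}(s-C_1)^{-1}\norm{\abs N^{1/2}\alpha'}\,\norm{\abs N^{1/2}\alpha}.
\]
Since $u$ is holomorphic, $\nabla^{0,1}\alpha=(\nabla^{0,1}\db g)\otimes u$. So, $\norm{\abs N^{1/2}\alpha}\leq C\norm g_{\mathcal C^2}$, and likewise for $\alpha'$.
\end{proof}

\begin{thm}\label{quantization}
For any compact K\"ahler manifold and smooth functions $f$ and $g$, as $s\to\infty$ through real values:
\begin{enumerate}
\item $\norm{T_s(f)T_s(g)-T_s(fg)}=O(s^{-1})$.
\item $\norm{[T_s(f),T_s(g)]-is^{-1}T_s(\{f,g\})}=O(s^{-2})$.
\item $\norm{T_s(f)}\to\sup\abs f$.
\end{enumerate}
\end{thm}
\begin{proof}
The first two claims are immediate from Lem.~\ref{product}.

For the third, take the limit of $\norm{T_s(f)}$ along any ultrafilter converging to $\infty$. By the first claim, this is a C*-seminorm on $\mathcal C(\M)$. It is nonzero because $\Hi_s\neq0$. So, it is the supremum of $\abs f$ over some nonempty closed set $Y\subset\M$.

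Let $g$ be real, and let $f_y$ be the composition of $f$ with the Hamiltonian flow of $g$ at time $y$, so that $\partial_yf_y=\{g,f_y\}$. By Lem.~\ref{product}, the derivative of
\[
e^{isyT_s(g)}\,T_s(f_y)\,e^{-isyT_s(g)}
\]
with respect to $y$ is $O(s^{-1})$, uniformly on bounded intervals. Thus $f$ and $f_y$ have the same seminorm, and $Y$ is invariant under all Hamiltonian flows. These act transitively on $\M$, so $Y=\M$.
\end{proof}

\section{Conclusions}
The question at the outset was how much of the theory of positive line bundles depends on integrality. For existence, embedding and quantization, integrality turns out to be a consequence of finite rank. Every compact complex manifold has positive holomorphic Hilbert bundles, with asymptotically any prescribed curvature (Thm.~\ref{main}). Their sections embed the manifold (Thm.~\ref{embedding}), and their duals generate all coherent sheaves (Thm.~\ref{coherent}).

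The K\"ahler condition is still visible, but it appears in the size of the error. A Hermitian form $\omega$ is K\"ahler exactly when $s\omega$ can be realized as a curvature with bounded error, and then the Toeplitz maps have the correct classical limit (Thm.~\ref{quantization}). Hawkins's bundles are the case in which the error is zero. That stronger condition, for all $s$, forces $\omega$ to vanish on spheres.
\medskip

Some things are not proved here. I have constructed each $Q_s$ separately, and I do not claim that the Toeplitz algebras form a continuous field at finite $s$. Nor does the construction provide a trace. On a non-K\"ahler manifold it cannot, because the trace of the curvature would be a K\"ahler form. It remains to be seen whether, on every compact K\"ahler manifold, the fibers can be taken to be finitely generated modules over a C*-algebra with a tracial state. That would make the $L^2$-index theorem available for arbitrary K\"ahler classes.

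\end{document}
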